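\documentclass{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[british]{babel}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\rca}{\mathbf{RCA_0}}
\newcommand{\aca}{\mathbf{ACA_0}}
\newcommand{\ztwo}{\mathbf{Z_2}}
\newcommand{\pica}[1]{\Pi^1_{#1}\text{-}\mathbf{CA_0}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bh}{\operatorname{BH}}
\newcommand{\rng}{\operatorname{rng}}
\newcommand{\ar}{\operatorname{ar}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\col}{\operatorname{Col}}
\newcommand{\res}{{\upharpoonright}}

\title{Bachmann-Howard Fixed Points of Ptykes}
\author{Claude}
\date{Autonomous unpublished manuscript}

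\begin{document}

\begin{abstract}
Freund has shown that $\Pi^1_1$-comprehension holds precisely if a certain fixed point $\bh(T)$ is well-founded for every dilator~$T$. We extend his construction to Girard's $n$-ptykes, by means of collapsing functions that bind variables. Over $\rca$, the resulting principle for $2$-ptykes is equivalent to $\Pi^1_2$-comprehension. For every $n\geq 1$, the principle for $n$-ptykes is equivalent to strong $\Sigma^1_n$-dependent choice. For $n\geq 3$ we prove that no statement of the same logical form is equivalent to $\Pi^1_n$-comprehension alone. As an application, we obtain explicit notation systems whose order types converge to the proof-theoretic ordinal of full second-order arithmetic.
\end{abstract}

\maketitle

\section{Introduction: Comprehension and well-foundedness}

Reverse mathematics measures a theorem by the set existence axioms that are needed to prove it (see~\cite{simpson}). The basic scale for such axioms is given by comprehension. A formula is $\Pi^1_n$ if it consists of $n$ alternating set quantifiers, the first of them universal, followed by a formula without set quantifiers. The theory $\pica{n}$ asserts that every such formula defines a subset of~$\mathbb N$. For $n=0$ this is $\aca$, and the union over all~$n$ is full second-order arithmetic~$\ztwo$.

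These theories are closely related to $\omega$-models. A countable collection $M$ of subsets of $\mathbb N$ is a \emph{$\beta_n$-model} if any $\Sigma^1_n$-formula with parameters from $M$ keeps its truth value when the set quantifiers are restricted to~$M$. We will use the following facts from~\cite[Sections~VII.6 and~VII.7]{simpson}, for $n\geq1$. Over $\aca$, every set lies in a $\beta_n$-model if, and only if, strong $\Sigma^1_n$-dependent choice holds. For $n=1$ and $n=2$ this principle is equivalent to $\Pi^1_n$-comprehension. For $n\geq 3$ it implies $\Pi^1_n$-comprehension, and it is conservative over $\pica{n}$ for $\Pi^1_4$-sentences.

A well-ordering principle expresses set existence in a different way: it asserts that some computable construction preserves well-foundedness. By a result of Girard~\cite{girard87} and Hirst~\cite{hirst}, arithmetical comprehension is equivalent over $\rca$ to the statement that $\omega^X$ is well-founded for every well-order~$X$. Here $\omega^X$ is the lexicographic order on the weakly descending finite sequences in~$X$. To reach $\Pi^1_1$-comprehension one has to take dilators as input, i.\,e.~uniform transformations of well-orders~\cite{girard-pi2}. Freund calls an order $X$ a Bachmann-Howard fixed point of a dilator $T$ if there is a collapse $\vartheta:T(X)\to X$ that preserves the order under a side condition. In~\cite{freund-categorical} he constructs a minimal such fixed point~$\bh(T)$. The following is the main theorem of that paper. It builds on~\cite{freund-equivalence}, and the base theory was lowered to $\rca$ in~\cite{freund-computable}.

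\begin{theorem}[Freund]\label{thm:freund}
The following are equivalent over $\rca$:
\begin{enumerate}[label=(\roman*)]
\item $\Pi^1_1$-comprehension holds.
\item If $T$ is a dilator, then $\bh(T)$ is a well-order.
\end{enumerate}
\end{theorem}

Further characterizations of $\Pi^1_1$-comprehension have been derived from this result~\cite{AFW,APW}. It has been extended to $\beta$-models of $\Pi^1_1$-comprehension by Rathjen~\cite{rathjen-wop} and to transfinite iterations of $\Pi^1_1$-comprehension by Freund and Rathjen~\cite{freund-rathjen}. All these principles lie far below $\Pi^1_2$-comprehension. On the next type level one meets the $2$-ptykes, which transform dilators into dilators. Freund~\cite{freund-pilot} has used them to characterize $\Pi^1_2$-induction along~$\mathbb N$, in a pilot study that names $\Pi^1_2$-comprehension as one of its motivations.

We extend Theorem~\ref{thm:freund} to all finite type levels. Section~\ref{sec:prelim} introduces $n$-structures, which are linear orders for $n=1$ and predilators for $n=2$. An $n$-ptyx is a transformation of $n$-structures that preserves well-foundedness. For each $n$-ptyx $T$ we construct an $n$-structure $\bh(T)$, which is primitive recursive in~$T$.

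\begin{theorem}\label{thm:main}
For each $n\geq 1$, the following are equivalent over $\rca$:
\begin{enumerate}[label=(\roman*)]
\item Arithmetical comprehension and strong $\Sigma^1_n$-dependent choice hold.
\item If $T$ is an $n$-ptyx, then $\bh(T)$ is well-founded.
\item Every $n$-ptyx has a well-founded Bachmann-Howard fixed point.
\end{enumerate}
In particular, $\Pi^1_2$-comprehension is equivalent to the statement that $\bh(T)$ is a dilator for every $2$-ptyx~$T$.
\end{theorem}

One might hope to replace (i) by $\Pi^1_n$-comprehension for all~$n$, perhaps after a change in the construction. This is impossible. Any statement of the form~(ii) has complexity $\Pi^1_{n+2}$, whatever computable construction takes the place of $\bh$, and we prove the following.

\begin{theorem}\label{thm:choice}
For $n\geq 3$, the $\Pi^1_{n+2}$-sentences that are provable in $\ztwo$ do not jointly imply $\Pi^1_n$-comprehension.
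\end{theorem}

Finally, we apply the fixed point constructions of levels $1,\dots,n$ in succession to one simple functor. This yields a primitive recursive order $O_n$ (see Definition~\ref{def:On}), which is a higher analogue of the notation system for the Bachmann-Howard ordinal. Write $\|\mathbf T\|$ for the proof-theoretic ordinal of a theory $\mathbf T$, i.\,e.~the supremum of the order types of the primitive recursive orders that $\mathbf T$ proves to be well-founded.

\begin{theorem}\label{thm:ordinal}
For each $n\geq 1$ we have $\|\pica{n-1}\|\leq\otp(O_n)<\|\pica{n}\|$. Hence $\|\ztwo\|=\sup_n\otp(O_n)$.
\end{theorem}

Ordinal analyses in this range are due to Rathjen~\cite{rathjen-Pi12} for $\Pi^1_2$-comprehension and to Arai~\cite{arai} for second-order arithmetic. Towsner~\cite{towsner-proofs} describes a cut elimination for $\ztwo$ without explicit ordinal bounds. What Theorem~\ref{thm:ordinal} adds is a notation system that is generated by a single collapsing rule. We do not give a cut elimination procedure, and we locate $\|\pica{n}\|$ only between $O_n$ and $O_{n+1}$.

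Let us explain the construction for $n=2$. We view a $2$-ptyx as a functor $T(A,F)$ of an order $A$ and a predilator~$F$. A fixed point is a predilator $F$ with natural collapsing functions
\begin{equation*}
\vartheta_A:T(A,F(A+\cdot))\to F(A).
\end{equation*}
The essential feature is the shift from $F$ to $F(A+\cdot)$. A subterm of $\vartheta_A(\sigma)$ may involve parameters from $A$ as well as variables above~$A$, and these variables are bound by~$\vartheta_A$. With this reading of subterms, Freund's conditions on a collapse can be kept unchanged. To prove well-foundedness, we instantiate the bound variables in a sum of all well-orders from a $\beta_2$-model. For the converse we use no ordinal analysis, in contrast to~\cite{freund-equivalence}. We show that any tree embeds into the fixed points of a second tree, which searches for a leftmost branch of the first.

Several ingredients have precursors. The construction by stages in Section~\ref{sec:construction} follows~\cite{freund-categorical}. Towsner~\cite{towsner-poly} treats collapsing functions as binders in his polymorphic ordinal notations. The link between leftmost branches and $\Pi^1_1$-comprehension is due to Marcone~\cite{marcone}. Lemma~\ref{lem:normal-form} is a version of the completeness of ptykes (see~\cite{girard-ressayre}).

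\section{Preliminaries: Ptykes and collapsing functions}\label{sec:prelim}

By Girard's normal form theorem, a dilator can be presented as a system of terms with rules of comparison. We use such presentations on all levels. The levels are fixed in the meta theory, and we argue in $\rca$ unless stated otherwise. ``Order preserving'' means strictly increasing.

We define \emph{$n$-structures} by recursion on~$n$. Each $n$-structure $A$ will have a linearly ordered set $|A|\subseteq\mathbb N$ of \emph{symbols}. Embeddings will be order preserving maps on symbols, and each set of symbols will span a substructure. The only $0$-structure is~$\emptyset$.

A \emph{type} is a possibly empty list $\mathbf m=(m_1,\dots,m_r)$ of levels. A structure of type $\mathbf m$ is a tuple of $m_i$-structures. Its set of symbols is the ordered sum of those of its components, and embeddings are taken componentwise. We write $f\leq g$ if $f(s)\leq g(s)$ holds for all symbols~$s$. A structure is finite if it has finitely many symbols. It is a \emph{shape} if, in addition, the symbols of each component form an initial segment of $\mathbb N$ with the usual order. Each finite structure is isomorphic to a unique shape, by a unique isomorphism.

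\begin{definition}\label{def:system}
A denotation system $F$ over $\mathbf m$ consists of a set $|F|\subseteq\mathbb N$ of symbols, a shape $\ar(s)$ of type $\mathbf m$ for each symbol~$s$ (its arity), and a linear order on
\begin{equation*}
F(A)=\{s(e)\mid s\in|F|\text{ and }e:\ar(s)\to A\text{ is an embedding}\}
\end{equation*}
for each finite $A$ of type~$\mathbf m$. For embeddings $f,g:A\to B$ we require that
\begin{enumerate}[label=(\roman*)]
\item the map $F(f):s(e)\mapsto s(f\circ e)$ is order preserving,
\item $f\leq g$ implies $F(f)(x)\leq F(g)(x)$ for all $x\in F(A)$ (monotonicity).
\end{enumerate}
An embedding $\eta:F\to G$ is an arity preserving map on symbols such that all maps $\eta_A:s(e)\mapsto\eta(s)(e)$ are order preserving. Symbols are ordered by the codes of their arities, and symbols $s,t$ with the same arity~$a$ are ordered like $s(\id)$ and $t(\id)$ in~$F(a)$. An $(m+1)$-structure is a denotation system over~$(m)$.
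\end{definition}

We put $\supp(s(e))=\rng(e)$. For infinite $A$ we define $F(A)$ in the same way, and we compare two terms in any finite substructure that contains their supports. If $A\subseteq B$ and $F\subseteq G$, then $F(A)$ is a suborder of $G(B)$.

\begin{definition}
The $0$-structure is well-founded. A tuple is well-founded if its components are. A denotation system $F$ is well-founded if $F(A)$ is a well-order for every well-founded~$A$. An $n$-ptyx is a well-founded denotation system over $(n-1,n)$.
\end{definition}

Thus $1$-structures are linear orders, as are denotation systems over the empty type. The $2$-structures are the predilators, and the well-founded ones are the dilators. An $n$-ptyx $T$ amounts to the endofunctor $F\mapsto T(\cdot,F)$ of $n$-structures. So a $1$-ptyx is a dilator, and a $2$-ptyx maps dilators to dilators, as in~\cite{freund-pilot}. Anything that embeds into a well-founded system is well-founded.

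These notions are readily coded. The comparison between $s(e)$ and $t(e')$ depends only on the position of $e$ and $e'$ in the structure $\rng(e)\cup\rng(e')$. By induction on the level, one can list the finitely many structures on a given finite set of symbols with given arities. So there are finitely many such positions for given $s$ and~$t$. The conditions of Definition~\ref{def:system} involve at most three terms at a time. Hence the finite structures of each type form a primitive recursive set of codes, and it is an arithmetical property of a set to code a denotation system. Well-foundedness of $n$-structures is~$\Pi^1_n$.

\begin{lemma}\label{lem:functors}
(a) Let $H$ be a functor from finite structures of type $\mathbf m$ to sets and injections. Assume that we have natural supports $\supp(x)\subseteq|A|$ for $x\in H(A)$, such that $x$ lies in the range of $H(\supp(x)\hookrightarrow A)$. Then each $x\in H(A)$ can be written uniquely as $H(e)(x_0)$, for a shape $a$, an embedding $e:a\to A$ and an $x_0\in H(a)$ with support~$|a|$.

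(b) Any natural family of order preserving maps $F(A)\to G(A)$ between denotation systems is induced by a unique embedding.
\end{lemma}
\begin{proof}
(a) Naturality forces $\rng(e)=\supp(x)$. This determines $a$ and $e$, and then $x_0$ by injectivity. The element $x_0$ exists by assumption, and it has full support by naturality.

(b) Given a symbol $s$ of $A$, extend $A$ by a copy $s'$ of $s$, placing each term $s'(e)$ immediately above~$s(e)$. Let $f$ be the inclusion into this extension, and let $f'$ differ from $f$ only by $f'(s)=s'$. Then $s\in\supp(x)$ is equivalent to $F(f)(x)\neq F(f')(x)$. So natural injections preserve supports. In particular they map terms $t(\id)$ to terms $t'(\id)$, which defines the embedding.
\end{proof}

In the situation of (a) we regard $(a,x_0)$ as a symbol of arity~$a$, and we identify $(a,x_0)(e)$ with $H(e)(x_0)$. A monotone functor into linear orders that has supports is thereby turned into a denotation system.

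\begin{lemma}[$\aca$]\label{lem:finite}
Finite structures are well-founded. The symbols of a well-founded structure are well-ordered.
\end{lemma}
\begin{proof}
Assume both claims for level~$m$, and let $F$ be an $(m+1)$-structure. If $F$ is finite and $A$ is well-founded, then any infinite sequence of terms $s_i(e_i)\in F(A)$ admits $i<j$ with $s_i=s_j$ and $e_i\leq e_j$, by Dickson's lemma for the well-order~$|A|$. By monotonicity the sequence is not descending. If $F$ is well-founded, then its symbols of arity $a$ embed into the well-order~$F(a)$.
\end{proof}

Let us remark that monotonicity is no restriction for well-founded systems; this will not be used below. Finite structures can be amalgamated. Inductively, one evaluates them at the Fra\"iss\'e limit of the previous level and amalgamates the resulting orders canonically, with the first order below the second in each gap of the common part. Given $f\leq g$, one thus finds embeddings $f_0\leq f_1\leq\dots$ such that each pair $(f_i,f_{i+1})$ is a copy of $(f,g)$. Their ranges span a well-founded structure, again by Dickson's lemma. So $F(g)(x)<F(f)(x)$ would contradict the well-foundedness of~$F$.

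Finite sums and $\omega$-indexed sums of $m$-structures are defined pointwise, so that $(Y+Z)(C)$ is the ordered sum $Y(C)+Z(C)$. The set of symbols is the disjoint union, and on level zero we put $\emptyset+\emptyset=\emptyset$. Sums preserve well-foundedness. We suppress the embeddings of the summands.

From now on we fix $n\geq 1$ and a type $\mathbf m$ with last entry $n-1$. Theorem~\ref{thm:main} only needs $\mathbf m=(n-1)$; the other entries serve as parameters in Section~\ref{sec:ordinals}. If $A$ has type $\mathbf m$ and $Y$ is an $(n-1)$-structure, then $A+Y$ is formed by adding $Y$ to the last component.

\begin{definition}
Let $F$ be a denotation system over $\mathbf m$. For $A$ of type $\mathbf m$, we write $F^A$ for the $n$-structure $Y\mapsto F(A+Y)$. Its symbols are the pairs $(b,\rho)$ of a shape $b$ and an element $\rho\in F(A+b)$ with $|b|\subseteq\supp(\rho)$. Embeddings $f:A\to A'$ and $\eta:F\to G$ induce embeddings $F^f:F^A\to F^{A'}$ and $\eta^A:F^A\to G^A$, given by
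\begin{equation*}
F^f(b,\rho)=(b,F(f+\id_b)(\rho))\qquad\text{and}\qquad\eta^A(b,\rho)=(b,\eta_{A+b}(\rho)).
\end{equation*}
\end{definition}

For a symbol $u=(b,\rho)$ of $F^A$ and $x\in F(A)$, we write $u<x$ if $\rho<x$ holds in $F(A+b)$. The relation $x\leq u$ is defined in the same way. Both relations are invariant under embeddings $A\to A'$. If $T$ is a denotation system over $(\mathbf m,n)$ and $\sigma\in T(A,G)$, then $K(\sigma)$ denotes the part of $\supp(\sigma)$ that lies in the last component~$G$.

\begin{definition}\label{def:collapse}
Consider denotation systems $T$ over $(\mathbf m,n)$ and $F$ over~$\mathbf m$. A Bachmann-Howard collapse is a family of functions
\begin{equation*}
\vartheta_A:T(A,F^A)\to F(A),
\end{equation*}
natural in the finite structure~$A$, such that all $\sigma,\tau\in T(A,F^A)$ satisfy:
\begin{enumerate}[label=(\roman*)]
\item If $\sigma<\tau$, and if $u<\vartheta_A(\tau)$ for all $u\in K(\sigma)$, then $\vartheta_A(\sigma)<\vartheta_A(\tau)$.
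\item For all $u\in K(\sigma)$ we have $u<\vartheta_A(\sigma)$.
\end{enumerate}
A system $F$ that admits such a family is a Bachmann-Howard fixed point of~$T$.
\end{definition}

For $\mathbf m=(0)$ we have $A=\emptyset$ and $F^A=F$, and we recover the definition from~\cite{freund-categorical}.

\section{The minimal fixed point and its well-foundedness}\label{sec:construction}

Fix a denotation system $T$ over $(\mathbf m,n)$. We build a chain $F_0\subseteq F_1\subseteq\dots$ of denotation systems over~$\mathbf m$, where $F_0$ has no symbols. Assume that the chain has been built up to~$F_k$. The functor $A\mapsto T(A,F_k^A)$ has supports: a symbol of $A$ belongs to the support of $\sigma$ if it lies in $\supp(\sigma)$, or in $\supp(\rho)$ for some $(b,\rho)\in K(\sigma)$. We let $F_{k+1}$ have the symbols that Lemma~\ref{lem:functors}(a) provides for this functor. The terms can then be written as
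\begin{equation*}
F_{k+1}(A)=\{\vartheta\sigma\mid\sigma\in T(A,F_k^A)\},\qquad F_{k+1}(f)(\vartheta\sigma)=\vartheta\,T(f,F_k^f)(\sigma).
\end{equation*}
For $k>0$, the inclusion $F_{k-1}\subseteq F_k$ makes $T(A,F_{k-1}^A)$ a suborder of $T(A,F_k^A)$. So we have $F_k(A)\subseteq F_{k+1}(A)$, and the notation $\vartheta\sigma$ is unambiguous. The \emph{height} of a term is the least $j$ such that it belongs to~$F_j$. Embeddings $A\to A'$ preserve heights. For $(b,\rho)\in K(\sigma)$, the height of $\rho$ is smaller than that of~$\vartheta\sigma$.

\begin{definition}\label{def:order}
By recursion on the sum of heights, simultaneously for all finite~$A$, we declare that $\vartheta\sigma<\vartheta\tau$ holds in $F_{k+1}(A)$ precisely in the following cases:
\begin{enumerate}
\item We have $\sigma<\tau$, and $u<\vartheta\tau$ holds for all $u\in K(\sigma)$.
\item We have $\tau<\sigma$, and $\vartheta\sigma\leq u$ holds for some $u\in K(\tau)$.
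\end{enumerate}
Here $\sigma$ and $\tau$ are compared in $T(A,F_k^A)$, while comparisons with $u=(b,\rho)$ take place in $F_{k+1}(A+b)$.
\end{definition}

The next two results show that $F_{k+1}$ is a denotation system that extends~$F_k$. They are proved by a joint induction on~$k$.

\begin{lemma}\label{lem:linear}
The relation $<$ is a linear order on $F_{k+1}(A)$. It extends the order on $F_k(A)$ and is preserved by the maps $F_{k+1}(f)$.
\end{lemma}
\begin{proof}
All claims are proved by induction on sums of heights. The map $F_{k+1}(f)$ preserves and reflects both clauses, since $T(f,F_k^f)$ is an order embedding, $K$ is natural, and the induction hypothesis covers~$f+\id_b$. The order on $F_k(A)$ was defined by the same clauses, so it is extended. Clearly $<$ is irreflexive. For $\sigma<\tau$, the induction hypothesis shows that clause~(1) for $\vartheta\sigma<\vartheta\tau$ is the negation of clause~(2) for $\vartheta\tau<\vartheta\sigma$. So distinct terms are related in exactly one direction.

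For transitivity it remains to exclude a cycle $\vartheta\pi<\vartheta\sigma<\vartheta\tau<\vartheta\pi$. We may assume that $\pi$ is the smallest of $\pi,\sigma,\tau$. Then the first inequality holds by~(1) and the last by~(2). Hence some $(b,\rho)\in K(\pi)$ satisfies $\rho<\vartheta\sigma<\vartheta\tau\leq\rho$ in $F_{k+1}(A+b)$. This contradicts asymmetry or the induction hypothesis.
\end{proof}

\begin{proposition}\label{prop:subterm}
For $\vartheta\tau\in F_{k+1}(A)$ and $u\in K(\tau)$ we have $u<\vartheta\tau$. Furthermore, $F_{k+1}$ is monotone.
\end{proposition}
\begin{proof}
For the first claim we may assume that $\vartheta\tau$ has height $k+1$. We show
\begin{equation*}
x\leq u\quad\Rightarrow\quad x<\vartheta\tau
\end{equation*}
for all finite $A'\supseteq A$ and $x\in F_k(A')$, by induction on the height of $x=\vartheta\pi$. The heights ensure $\pi\neq\tau$. If $\tau<\pi$, then clause~(2) applies. Assume $\pi<\tau$ and consider $(b',\rho')\in K(\pi)$. The claim for $F_k$ yields $\rho'<x$ in $F_k(A'+b')$. Since $x\leq u$ persists over $A'+b'$, we get $\rho'\leq u$, and inductively $\rho'<\vartheta\tau$. Now clause~(1) applies.

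Write $u=(b,\rho)$, and take $A'=A+b$ and $x=\rho$. Let $\iota_0,\iota_1:A+b\to A+b+b$ send $b$ to its first and second copy, respectively. The inequality $x\leq u$ means $F_k(\iota_0)(\rho)\leq F_k(\iota_1)(\rho)$. It holds because $\iota_0\leq\iota_1$ and $F_k$ is monotone. So we obtain $\rho<\vartheta\tau$, as claimed.

For monotonicity, consider $f\leq g$ and a term~$\vartheta\sigma$. As $F_k$ is monotone, we have $F_k^f\leq F_k^g$. As $T$ is monotone, the images $\sigma_f$ and $\sigma_g$ of $\sigma$ satisfy $\sigma_f\leq\sigma_g$. Any element of $K(\sigma_f)$ has the form $F_k^f(u)$ with $u\in K(\sigma)$, and the first claim yields $F_k^f(u)\leq F_k^g(u)<\vartheta\sigma_g$. So we have $\sigma_f=\sigma_g$, or else $\vartheta\sigma_f<\vartheta\sigma_g$ by clause~(1).
\end{proof}

\begin{definition}
We put $\bh(T)=\bigcup_{k\in\mathbb N}F_k$.
\end{definition}

A symbol of $\bh(T)$ is a finite object, and the symbols that occur inside it have smaller codes. So the finite subsystem of symbols with code below $N$ can be computed from $T$ by primitive recursion on~$N$. The statements that we have proved by induction are $\Pi^0_1$ in~$T$. Hence the construction is available in~$\rca$.

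\begin{theorem}\label{thm:fixed-point}
The system $\bh(T)$ is a Bachmann-Howard fixed point of~$T$, and it embeds into any other.
\end{theorem}
\begin{proof}
As supports are finite, $T(A,\bh(T)^A)$ is the union of the orders $T(A,F_k^A)$. The maps $\sigma\mapsto\vartheta\sigma$ form a collapse, by clause~(1) and Proposition~\ref{prop:subterm}.

Let $G$ be a fixed point with collapse~$\vartheta'$. Given an embedding $\eta_k:F_k\to G$, write $\sigma'=T(\id,\eta_k^A)(\sigma)$ and put $\eta_{k+1}(\vartheta\sigma)=\vartheta'_A(\sigma')$. These maps are natural, and inductively they extend~$\eta_k$. Note that $K(\sigma')$ is the image of $K(\sigma)$ under $\eta_k^A$. We show that $\vartheta\sigma<\vartheta\tau$ implies $\vartheta'_A(\sigma')<\vartheta'_A(\tau')$, by induction on the sum of heights. In case~(1), the induction hypothesis provides the premise of condition~(i) from Definition~\ref{def:collapse}. In case~(2) it yields $\vartheta'_A(\sigma')\leq u$ for some $u\in K(\tau')$, and condition~(ii) applies. By Lemma~\ref{lem:functors}(b) we obtain an embedding~$\eta_{k+1}$. The union of the $\eta_k$ is as required.
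\end{proof}

\begin{theorem}[$\aca$]\label{thm:wf}
Assume that every set lies in a $\beta_n$-model. If $T$ is well-founded, then so is $\bh(T)$.
\end{theorem}
\begin{proof}
Write $F=\bh(T)$ and $\mathbf m=(\mathbf p,n-1)$. Fix a well-founded $P$ of type~$\mathbf p$ and a $\beta_n$-model $M$ that contains $T$ and~$P$. Let $Y_0,Y_1,\dots$ list the well-founded $(n-1)$-structures in~$M$, each of them infinitely often. By Lemma~\ref{lem:finite} the list includes all finite ones. We put
\begin{equation*}
X_i=(P,Y_0+\dots+Y_{i-1})\in M\qquad\text{and}\qquad X=(P,Y_0+Y_1+\dots).
\end{equation*}
Then $X$ is well-founded. As supports are finite, $F(X)$ consists of the terms $\vartheta\sigma$ with $\sigma\in T(X,F^X)$, and these are compared as in Definition~\ref{def:order}. By $\Pi^1_1$-comprehension, let $W$ be the set of elements of $F(X)$ at which no infinite descending sequence starts.

Consider a symbol $u=(b,\rho)$ of~$F^X$, and let $j$ be so large that $\rho\in F(X_j+b)$. For any embedding $e:b\to Y_j$, we call
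\begin{equation*}
F(\id+e)(\rho)\in F(X_j+Y_j)\subseteq F(X)
\end{equation*}
a \emph{$j$-instance} of~$u$. Instances have the same height as~$\rho$, and they exist for infinitely many~$j$. If $x$ lies in $F(X_j)$, then every $j$-instance of $u$ compares with $x$ as $u$ does. Let $G\subseteq F^X$ consist of the symbols $u$ such that, for all sufficiently large~$j$, all $j$-instances of $u$ lie in~$W$.

We first show that $G$ is well-founded. Otherwise there is a well-founded $Y$ and a descending sequence in $G(Y)\subseteq F(X+Y)$. Let its first term have symbol $u=(b,\rho)$, say with $\rho\in F(X_i+b)$. We can write $X+Y$ as $X_i+Y'$ with well-founded~$Y'$. So the following $\Sigma^1_n$-statement with parameters in $M$ is true: there are a well-founded~$Y'$, an embedding $e:b\to Y'$ and a descending sequence in $F(X_i+Y')$ that starts with $F(\id+e)(\rho)$. Hence we find such a $Y'$ in~$M$. It is equal to $Y_j$ for infinitely many $j\geq i$. For these~$j$, the inclusion of $X_i+Y_j$ into $X$ shows that $u$ has a $j$-instance outside~$W$. This contradicts $u\in|G|$.

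It follows that $T(X,G)$ is a well-order. It consists of the $\sigma\in T(X,F^X)$ with $K(\sigma)\subseteq|G|$. We claim that $\vartheta\tau\in W$ holds for all $\tau\in T(X,G)$. If not, let $\tau$ be the least counterexample. Among the terms below $\vartheta\tau$ that lie outside~$W$, pick $\vartheta\sigma$ with minimal height.

Suppose that $\vartheta\sigma<\vartheta\tau$ holds by clause~(2). Then we have $\vartheta\sigma\leq u$ for some $u\in|G|$. For a suitable large~$j$, the symbol $u$ has a $j$-instance in $W$ that bounds~$\vartheta\sigma$. This contradicts $\vartheta\sigma\notin W$. So clause~(1) applies. For $u\in K(\sigma)$ and large~$j$, all $j$-instances of $u$ lie below $\vartheta\tau$ and have smaller height than~$\vartheta\sigma$. Hence they lie in~$W$. This shows $\sigma\in T(X,G)$. As $\sigma<\tau$, we have a contradiction with the choice of~$\tau$.

Now an induction on heights yields $W=F(X)$. Indeed, if all terms of smaller height than $\vartheta\sigma$ lie in~$W$, then we have $K(\sigma)\subseteq|G|$, and the claim applies. So $F^X=G$ is well-founded. Since $F(P,Y)$ embeds into $F(X+Y)=F^X(Y)$, it is a well-order for every well-founded~$Y$.
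\end{proof}

\section{Labelled trees and leftmost branches}\label{sec:trees}

In this section we work in $\aca$, except in the final proof. We code finite sequences so that the code of $u$ is at least its length $\len(u)$, and so that proper initial segments have smaller codes. Branches are always infinite.

\begin{definition}\label{def:tree}
A tree of type $\mathbf p$ is a tree $U\subseteq\mathbb N^{<\omega}$ with a finite structure $B_u$ of type $\mathbf p$ for each node~$u$, called its label. We require that the root has empty label and that $B_u\subseteq B_v$ when $v$ extends~$u$. The label of a branch $h$ is $B_h=\bigcup_iB_{h\res i}$.

Let $U(A)$ consist of the pairs $x=(u,e)$ of a node $u$ and an embedding $e:B_u\to A$. It is a tree with $x\res i=(u\res i,e\res B_{u\res i})$. We say that $x$ lies left of $y=(v,e')$ if there is an $i<\len(u),\len(v)$ with $x\res i=y\res i$ such that
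\begin{itemize}
\item $u(i)<v(i)$, or
\item $u(i)=v(i)$, the maps $e$ and $e'$ differ on $B_{u\res(i+1)}$, and $e(s)<e'(s)$ holds for the least symbol $s$ of this label at which they differ.
\end{itemize}
We put $x<y$ if $x$ properly extends $y$ or lies left of~$y$.
\end{definition}

With this Kleene-Brouwer order, $U$ is a denotation system over~$\mathbf p$. Its symbols are the nodes, and the arity of $u$ is the shape of~$B_u$. When we call $U$ well-founded, we refer to this denotation system.

\begin{lemma}\label{lem:KB}
If the label of some branch embeds into~$A$, then $U(A)$ is ill-founded. The converse holds for well-founded~$A$. Hence $U$ is well-founded precisely if no branch has a well-founded label.
\end{lemma}
\begin{proof}
The first claim is clear. If $A$ is well-founded, then the immediate successors of any element of $U(A)$ are well-ordered, by Lemma~\ref{lem:finite}. Given a descending sequence, it follows by induction on $i$ that almost all its members have length at least $i$ and the same restriction to~$i$. These restrictions determine a branch $h$ and an embedding of $B_h$ into~$A$.
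\end{proof}

We now pass from $U$ to a tree that searches for a branch of $U$ together with a bound on everything to its left.

\begin{definition}
Let $U$ be a tree of type~$\mathbf m$. For a node $u$, let $L_u\subseteq U^{B_u}$ consist of the symbols $(b,(v,e))$ such that the code of $v$ is below $\len(u)$ and $(v,e)$ lies left of $(u,\id)$ in $U(B_u+b)$. Let $U^+$ be the tree of type $(\mathbf m,n)$ that has the nodes of $U$ and the labels $(B_u,L_u)$.
\end{definition}

The structure $L_u$ is finite, since $b$ is isomorphic to a substructure of the last component of~$B_v$. It grows with~$u$. For a branch $h$ and $L_h=\bigcup_iL_{h\res i}$ we have
\begin{equation}\label{eq:left}
L_h(Y)=\{z\in U(B_h+Y)\mid z\text{ lies left of }(h\res i,\id)\text{ for some }i\}.
\end{equation}
The following result accounts for the strength of our principle.

\begin{theorem}\label{thm:tree}
If $U^+$ embeds into~$T$, then $U$ embeds into every Bachmann-Howard fixed point $F$ of~$T$.
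\end{theorem}
\begin{proof}
Embeddings preserve the order and the supports. By composition we thus obtain a collapse $\vartheta_A:U^+(A,F^A)\to F(A)$. Let $U_k\subseteq U$ consist of the nodes with code below~$k$. We construct an increasing sequence of embeddings $\gamma_k:U_k\to F$, starting with the empty one.

Given $\gamma_k$, consider $x=(u,e)\in U_{k+1}(A)$. The nodes that occur in $L_u$ have smaller codes than~$u$, so that $L_u\subseteq U_k^{B_u}$. We can thus put
\begin{equation*}
x^+=\bigl(u,\,e,\,F^e\circ\gamma_k^{B_u}\res L_u\bigr)\in U^+(A,F^A)\qquad\text{and}\qquad\gamma_{k+1}(x)=\vartheta_A(x^+).
\end{equation*}
These maps are natural in~$A$, and inductively they extend~$\gamma_k$. By Lemma~\ref{lem:functors}(b) it suffices to show that they preserve the order.

The last entry of $x^+$ sends $(b,\rho)\in|L_u|$ to $(b,\gamma_k(z))$, where $z=U(e+\id_b)(\rho)$. For $(b,\rho)\in|L_{u\res i}|$ this value depends only on $x\res i$. Hence we have $(x\res i)^+=x^+\res i$. Also, the symbols of $B_u$ precede those of $L_u$ in the label $(B_u,L_u)$. It follows that $x<y$ implies $x^+<y^+$.

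We now show that $x<y$ implies $\gamma_{k+1}(x)<\gamma_{k+1}(y)$, for all $A$ and $y\in U_{k+1}(A)$, by induction on the code of the node~$u$ of~$x$. Each element of $K(x^+)$ has the form $(b,\gamma_k(z))$ as above. Here $z$ lies left of $x$ in $U(A+b)$, so that $z<y$. The node of $z$ has smaller code than~$u$. So the induction hypothesis yields $\gamma_k(z)<\gamma_{k+1}(y)$ in $F(A+b)$. Thus all elements of $K(x^+)$ lie below $\vartheta_A(y^+)$. Condition~(i) of Definition~\ref{def:collapse} gives $\vartheta_A(x^+)<\vartheta_A(y^+)$.
\end{proof}

Next, we represent formulas by trees. It is convenient to let second-order variables range over functions $\mathbb N\to\mathbb N$. Write $f\oplus g$ for the function that lists $f$ at the even and $g$ at the odd positions. Let $\varphi_0(w)$ say that machine number $w(0)$ halts with oracle~$w$, and put
\begin{equation*}
\varphi_{j+1}(f)\quad:\Leftrightarrow\quad\exists g\,\neg\varphi_j(f\oplus g).
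\end{equation*}
A function $w=f\oplus g$ with $\neg\varphi_j(w)$ is called a \emph{witness} for $\varphi_{j+1}(f)$. By Kleene's normal form theorem, any $\Sigma^1_j$-formula $\exists g\,\psi(f,g)$ is equivalent to $\varphi_j(f')$, where $f'$ arises by prefixing an index to~$f$. A suitable $g$ is primitive recursive in any witness. Writing $\prec_j$ for $\Sigma^1_j$-elementarity, we get the following Tarski-Vaught test for $j\geq 1$.
\begin{itemize}
\item[(TV)] Let $N'$ be the universe or a countable $\omega$-model of $\aca$. Let $N\subseteq N'$ be countable, non-empty and closed under primitive recursive operators. Assume that $N$ contains a witness in the sense of $N'$ whenever $f\in N$ and $N'\vDash\varphi_j(f)$. Then $N\prec_jN'$.
\end{itemize}

For a tree $V$, let $V[f]$ be the subtree of nodes $v$ with $v(2i)=f(i)$ for $2i<\len(v)$. We define trees $V_j$ of type $(j-1)$, which are thus $j$-structures. The tree $V_1$ consists of the root and the $v$ such that machine $v(0)$ with oracle $v$ does not halt within $\len(v)$ steps. Its labels are empty. The tree $V_{j+1}$ is all of $\mathbb N^{<\omega}$. The label of $v$ is the substructure of $V_j$ that consists of the nodes in $V_j[v]$ with code below $\len(v)$; this makes sense because such nodes are shorter than~$v$. So a branch $w$ of $V_{j+1}$ has label~$V_j[w]$.

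\begin{lemma}\label{lem:normal-form}
For $j\geq 1$, the witnesses for $\varphi_j(f)$ are the branches of $V_j[f]$ with well-founded label. Hence $\varphi_j(f)$ fails precisely if $V_j[f]$ is well-founded.
\end{lemma}
\begin{proof}
The first claim is clear for $j=1$. It implies the second by Lemma~\ref{lem:KB}. The second claim for $j$ implies the first for~$j+1$.
\end{proof}

We now describe a tree that extends the branches of a given tree to $\omega$-models. Using Cantor's pairing function, we split a function $h$ into
\begin{equation*}
g(i)=h(\langle 0,i\rangle),\qquad c_k=h(\langle k+1,0\rangle),\qquad w_k(i)=h(\langle k+1,i+1\rangle).
\end{equation*}
We call $(c_k,w_k)$ the $k$-th column. All positions before that of $c_k$ belong to $g$ or to earlier columns. Put $f_k=\Theta_k(g,w_0,\dots,w_{k-1})$, for an effective list $(\Theta_k)$ in which every primitive recursive operator occurs, with dummy arguments added. Then $N_h=\{f_k\mid k\in\mathbb N\}$ is the closure of $g$ and the $w_k$ under primitive recursive operators. The value $c_k=0$ will announce that $w_k$ is a witness for $\varphi_n(f_k)$.

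\begin{definition}
Let $S$ be a tree of type $\mathbf p$ with labels~$P_s$. We define a tree $S\langle n\rangle$ of type $(\mathbf p,n-1)$. A finite sequence $u$, read as the beginning of~$h$, specifies initial segments $s$ of $g$ and $v_k$ of~$w_k$. It is a node if $s\in S$, and if the following holds for each $k$ such that $u$ specifies $c_k=0$: we have $v_k\in V_n$, and $v_k(2i)=f_k(i)$ whenever $2i<\len(v_k)$ and $f_k(i)$ is computed from $u$ within $\len(u)$ steps. The label of $u$ is $(P_s,A_u)$, where $A_u$ is the sum of the labels of the nodes $v_k\in V_n$ for these~$k$.
\end{definition}

We tag the symbols of each summand of $A_u$ by its index~$k$, so that the labels grow by inclusion.

\begin{lemma}\label{lem:columns}
(a) The system $S$ embeds into $P\mapsto S\langle n\rangle(P,\emptyset)$.

(b) Let $h$ be a branch of $S\langle n\rangle^+$ with label $(P_g,A_h,L_h)$. If $c_k=0$, then $w_k$ is a branch of $V_n[f_k]$ whose label embeds into~$A_h$. If $c_k\neq 0$, then $V_n[f_k]$ embeds into~$L_h$.
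\end{lemma}
\begin{proof}
(a) Map $s$ to the shortest sequence that specifies $s$ as the beginning of $g$ and has the entry $1$ in all other positions. This is a node with label $(P_s,\emptyset)$. The induced maps preserve proper extension and the relation ``left of''.

(b) The first claim holds by definition. Assume $c_k\neq 0$. For $v\in V_n[f_k]$, let $u_v$ be the shortest sequence that specifies the beginning $(0,v)$ of column~$k$, agrees with $h$ on $g$ and the earlier columns, and has the entry $1$ throughout the later columns. It is a node, because $f_0,\dots,f_k$ depend only on the part that agrees with~$h$. Its label has the form $B+C$, where $B\subseteq(P_g,A_h)$ and $C$ is the label of~$v$. So we can define natural maps
\begin{equation*}
V_n[f_k](Y)\to S\langle n\rangle(P_g,A_h+Y),\qquad(v,e)\mapsto(u_v,\id_B+e).
\end{equation*}
They preserve proper extension. If two arguments first differ at position~$i$, then their images first differ at position $\langle k+1,i+1\rangle$, and in the same way. So the maps preserve the order. Each image agrees with $(h,\id)$ before the position of~$c_k$, where it has the smaller entry~$0$. By~(\ref{eq:left}) it lies in $L_h(Y)$. We conclude by Lemma~\ref{lem:functors}(b).
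\end{proof}

We now have all ingredients for our main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:wf} shows that (i) implies~(ii), and Theorem~\ref{thm:fixed-point} shows that (ii) implies~(iii). Assume~(iii).

We first derive arithmetical comprehension in $\rca$. For a well-order $X$, we have an $n$-ptyx $T(A,F)=1+X\times F(\emptyset)$, where the product is ordered lexicographically. Let $F$ be a well-founded fixed point with collapse~$\vartheta$, and write $0$ for the element of the summand~$1$. Define $\gamma:\omega^X\to F(\emptyset)$ by
\begin{equation*}
\gamma(\langle\rangle)=\vartheta_\emptyset(0)\qquad\text{and}\qquad\gamma(\langle x\rangle^\frown s')=\vartheta_\emptyset(x,\gamma(s')).
\end{equation*}
We show that $s<t$ implies $\gamma(s)<\gamma(t)$, by induction on $\len(s)+\len(t)$. The induction hypothesis shows that the arguments of $\vartheta_\emptyset$ are in the right order. For $s=\langle x\rangle^\frown s'$ we have $s'<s<t$, so that it also yields $\gamma(s')<\gamma(t)$. Hence condition~(i) of Definition~\ref{def:collapse} applies. It follows that $\omega^X$ is well-founded. By the result of Girard and Hirst we obtain~$\aca$.

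Given a function $g$, let $S$ be the tree of its initial segments, which has the empty type. Put $U=S\langle n\rangle$. A branch with $c_k=1$ for all $k$ has empty label. So $U$ is not well-founded. By~(iii) and Theorem~\ref{thm:tree}, the system $U^+$ cannot be an $n$-ptyx. Lemma~\ref{lem:KB} yields a branch $h$ such that $A_h$ and $L_h$ are well-founded. We now apply Lemmas~\ref{lem:normal-form} and~\ref{lem:columns}(b). If $c_k=0$, then $w_k\in N_h$ is a witness for $\varphi_n(f_k)$. If $c_k\neq 0$, then $\varphi_n(f_k)$ fails. By~(TV), the set $N_h$ is a $\beta_n$-model that contains~$g$. This yields~(i).
\end{proof}

\section{Ordinal notations for second-order arithmetic}\label{sec:ordinals}

For a linear order $X$, let $\varepsilon(X)$ be the usual system of hereditary Cantor normal forms with an $\varepsilon$-number $\varepsilon_x$ for each $x\in X$. An embedding $f$ acts by the substitution $\varepsilon_x\mapsto\varepsilon_{f(x)}$, which commutes with addition, multiplication and exponentiation. We put $D(X)=\varepsilon(X+1)$ and write $\Omega$ for the $\varepsilon$-number of the added top element. By~\cite{marcone-montalban}, it is provable in $\pica{1}$ that $D$ is a dilator.

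\begin{definition}\label{def:On}
Fix $n\geq 1$. Consider tuples $P=(A_n,F_n,\dots,A_1,F_1)$, where $A_j$ is a $(j-1)$-structure and $F_j$ is a $j$-structure. With $|P|$ as the order of symbols, put
\begin{equation*}
\Phi(P)=|P|+\sum_{j=2}^n\bigl(A_j(A_{j-1})+F_j(F_{j-1})\bigr).
\end{equation*}
We define denotation systems $T_j$ with arguments $(A_n,F_n,\dots,A_j,F_j)$ by
\begin{equation*}
T_1=D\circ\Phi\qquad\text{and}\qquad T_{j+1}(Q)=\bh(T_j)(Q,\emptyset).
\end{equation*}
Here $\bh(T_j)$ is formed on level~$j$, and $Q$ lists the arguments before~$A_j$. The system $T_{n+1}$ has no arguments. It is the linear order~$O_n$.
\end{definition}

We need a functorial bound on the provable dilators of $\aca$. A pointwise bound is due to Catlow~\cite{catlow}, and a functorial analysis was announced by Aguilera and Pakhomov in~\cite{AP}. We give a direct proof of the version that we use. It relies on the familiar link between Turing jumps and exponentiation (cf.~\cite{marcone-montalban}). It also uses Gentzen's bound: a primitive recursive strict partial order has rank below $\varepsilon_0$ if $\aca$ proves it well-founded (see~\cite{arai-orders} for this form).

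\begin{lemma}\label{lem:aca}
Let $W$ be a primitive recursive tree of type $(1)$, so that its labels $B_u$ are linear orders. If $\aca$ proves that every branch of $W$ has an ill-founded label, then $W$ embeds into~$D$.
\end{lemma}
\begin{proof}
By a \emph{rank} on $W$ we mean a natural family of maps $r:W(X)\to D(X)$, for finite~$X$, such that $r(y)<r(x)$ when $y$ properly extends~$x$.

\emph{Step 1: Removing a jump.} Let $W'$ consist of the pairs $(u,t)$ of a node $u\in W$ and an equally long sequence $t$ in $\mathbb N\cup\{\infty\}$, subject to the following condition. We read $t(i)$ as a guess for the running time of machine~$i$, and no guess may be refuted by running the machines for $\len(u)$ steps with oracle~$u$. The label of $(u,t)$ is~$B_u$. A branch of $W'$ is a branch of $W$ together with the true running times, which compute its Turing jump.

We claim that a rank $r'$ on $W'$ yields a rank on~$W$. For $i<\len(u)$, let $t_u(i)$ be the running time of machine $i$ if it halts within $\len(u)$ steps with oracle~$u$, and let $t_u(i)=\infty$ otherwise. For $x=(u,e)$ we put $x_i=((u,t_u),e)\res i$ and
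\begin{equation*}
r(x)=\Bigl(\sum_{i<\len(u),\ t_u(i)=\infty}\omega^{r'(x_i)}\Bigr)+\omega^{r'(x_{\len(u)})}\cdot 2.
\end{equation*}
The exponents decrease with~$i$. Let $y=(v,e')$ properly extend~$x$. If $t_v$ extends $t_u$, then the final summand of $r(x)$ is replaced by at most one copy of $\omega^{r'(x_{\len(u)})}$ and smaller powers. Otherwise, let $i$ be the first position with $t_v(i)\neq t_u(i)$. Then $t_u(i)=\infty$, and $y_j=x_j$ for $j\leq i$. So the summands before $i$ are unchanged, the summand $\omega^{r'(x_i)}$ disappears, and all later summands of $r(y)$ have smaller exponents. In both cases $r(y)<r(x)$.

\emph{Step 2: Existence of a rank.} For some $k$, the theory $\aca$ proves that the $k$-th jump of any branch $h$ computes a descending sequence in~$B_h$. Otherwise, compactness would yield a model with a branch $h$ for which no standard $k$ works, and the sets that are computable in standard jumps of $h$ would form a model of $\aca$ in which $B_h$ is well-founded. A few more jumps find the least suitable index. So there are a tree $Z$, obtained from $W$ by finitely many applications of Step~1, and a single machine that computes from each branch of $Z$ a descending sequence in its label, provably in~$\aca$.

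For $z\in Z$, run this machine for $\len(z)$ steps with oracle~$z$. Let $d_z$ be the longest initial part of the output that is a descending sequence in the label of~$z$. Then $d_z$ grows with~$z$, and $\aca$ proves that it is unbounded along every branch. By Gentzen's bound there are ordinals $o(z)<\varepsilon_0$ such that $o(z')<o(z)$ whenever $z'$ properly extends $z$ and $d_{z'}=d_z$. Put $r(z,e)=\Omega+o(z)$ if $d_z$ is empty, and $r(z,e)=\varepsilon_{e(a)}+o(z)$ if $d_z$ has last entry~$a$. This is a rank on~$Z$. By Step~1 we get a rank $r$ on~$W$.

\emph{Step 3: From a rank to an embedding.} For $x=(u,e)\in W(X)$ and $i<\len(u)$, let $s_0<\dots<s_{l-1}$ enumerate $B_{u\res(i+1)}$. With $\Lambda=\Omega^{\omega+1}$ we put
\begin{align*}
q_i(x)&=\Omega^\omega\cdot u(i)+\Omega^{l-1}\cdot\varepsilon_{e(s_0)}+\dots+\Omega^0\cdot\varepsilon_{e(s_{l-1})}<\Lambda,\\
\gamma(x)&=\Bigl(\sum_{i<\len(u)}\Lambda^{2\cdot r(x\res i)}\cdot q_i(x)\Bigr)+\Lambda^{2\cdot r(x)+1}.
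\end{align*}
The exponents of $\Lambda$ are strictly decreasing. If $y$ properly extends~$x$, then the last summand of $\gamma(x)$ is replaced by smaller ones. If $y$ lies left of $x$ and they first differ at position~$i$, then the earlier summands agree and $q_i(y)<q_i(x)$. So $\gamma$ is order preserving. As it is natural, Lemma~\ref{lem:functors}(b) applies.
\end{proof}

Given a primitive recursive linear order $\lhd$, let $S_{n+1}$ be the tree of its finite descending sequences, which has the empty type. For $j=n,\dots,1$ we put $S_j=S_{j+1}\langle j\rangle^+$. These trees are primitive recursive. The labels of $S_1$ are tuples as in Definition~\ref{def:On}.

\begin{proposition}\label{prop:models}
Assume that $\pica{n-1}$ proves $\lhd$ well-founded. Then $\aca$ proves that $\Phi(P)$ is ill-founded whenever $P$ is the label of a branch of~$S_1$.
\end{proposition}
\begin{proof}
We argue in $\aca$. Suppose that a branch $h_1$ of $S_1$ has label $P=(A_n,F_n,\dots,A_1,F_1)$ with $\Phi(P)$ well-founded. A branch $h_j$ of $S_j$ has a branch $h_{j+1}$ of $S_{j+1}$ as its component~$g$. Put $N_j=N_{h_j}$ for $1\leq j\leq n$, and let $N_0$ be the universe. Then $h_j\in N_{j-1}$ and $N_j\subseteq N_{j-1}$. We write $c^j_k,w^j_k,f^j_k$ for the data associated with~$h_j$. Lemma~\ref{lem:columns}(b) applies to $h_j$, with $A_j$ and $F_j$ as the last two components of the label. For $j=1,\dots,n$ we show
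\begin{equation}\label{eq:flags}
N_j\prec_jN_{j-1}\qquad\text{and}\qquad c^j_k=0\ \Leftrightarrow\ N_j\vDash\varphi_j(f^j_k)\quad\text{for all }k.
\end{equation}
Note that the first part ensures inductively that $N_j$ satisfies $\aca$. By~(TV) it suffices to prove two things: if $c^j_k=0$, then $w^j_k$ is a witness for $\varphi_j(f^j_k)$ in the sense of~$N_{j-1}$; and if $c^j_k\neq 0$, then $\varphi_j(f^j_k)$ fails in~$N_{j-1}$. For $j=1$ both follow from Lemma~\ref{lem:columns}(b), since $F_1$ is a suborder of~$|P|$. Now let $j>1$.

Assume $c^j_k=0$ and put $w=w^j_k$. Then $w$ is a branch of $V_j[f^j_k]$, and its label $V_{j-1}[w]$ embeds into~$A_j$. We have $w=f^{j-1}_l$ for some~$l$. If $c^{j-1}_l=0$, then $V_{j-1}[w]$ has a branch whose label embeds into~$A_{j-1}$. By Lemma~\ref{lem:KB} this makes $A_j(A_{j-1})$ ill-founded, which is impossible. So~(\ref{eq:flags}) for $j-1$ yields $N_{j-1}\vDash\neg\varphi_{j-1}(w)$, as required.

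Assume $c^j_k\neq 0$, so that $V_j[f^j_k]$ embeds into~$F_j$. Suppose that $w=f^{j-1}_l$ is a witness for $\varphi_j(f^j_k)$ in~$N_{j-1}$. By~(\ref{eq:flags}) for $j-1$ we have $c^{j-1}_l\neq 0$. So $V_{j-1}[w]$ embeds into $F_{j-1}$. But $V_{j-1}[w]$ is the label of the branch $w$ of $V_j[f^j_k]$. This makes $F_j(F_{j-1})$ ill-founded, which is again impossible. We have proved~(\ref{eq:flags}).

Next, we show that $N_n$ satisfies $\Pi^1_{n-1}$-comprehension. For $n=1$ this has been noted. For $n>1$, let $\psi$ be a $\Pi^1_{n-2}$-formula with parameters in~$N_n$. Since $h_n\in N_{n-1}$, the model $N_n$ has a code in~$N_{n-1}$. Using arithmetical comprehension and $N_n\prec_nN_{n-1}$, we find a set $E$ and a sequence $(g_k)$ in $N_{n-1}$ such that this model satisfies
\begin{equation*}
\forall k\,\bigl[(k\in E\to\psi(k,g_k))\land(k\notin E\to\forall g\,\neg\psi(k,g))\bigr].
\end{equation*}
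The existence of such $E$ and $(g_k)$ is a $\Sigma^1_n$-statement. So it holds in~$N_n$, which yields the desired comprehension. Thus $N_n$ satisfies the finitely many axioms that are used to prove $\lhd$ well-founded. But it contains the descending sequence~$h_{n+1}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ordinal}]
Work in $\aca$ with strong $\Sigma^1_n$-dependent choice. The system $T_1$ is well-founded, by Lemma~\ref{lem:finite} and since $D$ is a dilator. By $n$ applications of Theorem~\ref{thm:wf}, the order $O_n$ is well-founded. By conservativity, $\pica{n}$ proves that $O_n$, and hence $O_n+1$, is well-founded. This gives the second inequality.

For the first inequality, assume that $\pica{n-1}$ proves $\lhd$ well-founded. Let $W$ arise from $S_1$ by replacing each label $P_u$ with the finite order $\Phi(P_u)$. By Proposition~\ref{prop:models} and Lemma~\ref{lem:aca}, the tree $W$ embeds into~$D$. The natural maps
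\begin{equation*}
S_1(P)\to W(\Phi(P)),\qquad(u,e)\mapsto(u,\Phi(e))
\end{equation*}
commute with restriction. They preserve the order, because $|P_u|$ is an initial segment of $\Phi(P_u)$ on which $\Phi(e)$ acts as~$e$. Hence $S_1$ embeds into~$T_1$.

If $S_j=S_{j+1}\langle j\rangle^+$ embeds into~$T_j$, then $S_{j+1}\langle j\rangle$ embeds into $\bh(T_j)$, by Theorem~\ref{thm:tree}. By Lemma~\ref{lem:columns}(a) it follows that $S_{j+1}$ embeds into~$T_{j+1}$. After $n$ steps we have embedded $S_{n+1}$ into~$O_n$. The Kleene-Brouwer order on $S_{n+1}$ has order type at least the rank of this tree, which is $\otp(\lhd)$.
\end{proof}

\section{The role of choice}

It remains to prove Theorem~\ref{thm:choice}. We fix $n\geq 3$ and argue in $\mathbf{ZFC}$. As the theorem is an arithmetical statement, we may prove it in a forcing extension of~$L$. We use a chain of models of the kind that Feferman and L\'evy introduced to refute countable choice (see~\cite[Remark~VII.6.3]{simpson}, and~\cite{jech} for the standard facts about forcing and~$L$). Ordinals below $\omega^\omega$ are identified with their notations.

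\begin{lemma}\label{lem:chain}
In a forcing extension of $L$ there are $\omega$-models $R_\xi$ of $\ztwo$ for $\xi<\omega^\omega$, as well as a $\Sigma^1_n$-formula $\chi$, with the following properties:
\begin{enumerate}[label=(\alph*)]
\item We have $R_\zeta\prec_{n-1}R_\xi$ for $\zeta<\xi$, and $R_\xi=\bigcup_{\zeta<\xi}R_\zeta$ when $\xi$ is a limit.
\item We have $R_\xi\vDash\chi(\zeta)$ precisely if $\zeta<\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $m=n-2\geq 1$. Let $C$ be the closed unbounded class of uncountable limit cardinals $\lambda$ of $L$ such that $L_\lambda$ is $\Sigma_m$-elementary in~$L$. Write $\xi\mapsto\lambda_\xi$ for its increasing enumeration. Let $G$ be generic over $L$ for the L\'evy collapse $\col(\omega,{<}\lambda_{\omega^\omega})$, and put
\begin{equation*}
R_\xi=\bigcup_{\mu<\lambda_\xi}\mathcal P(\mathbb N)\cap L[G\res\mu].
\end{equation*}
The chain is continuous at limits. The forcing above $\mu$ is weakly homogeneous, by coordinatewise automorphisms that do not change~$R_\xi$. So a set that is definable over $R_\xi$ from parameters in $L[G\res\mu]$ lies in $L[G\res\mu]$. Hence $R_\xi$ satisfies~$\ztwo$.

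Let $\lambda=\lambda_\xi$. Each element of $R_\xi$ has a nice $\col(\omega,{<}\mu)$-name for some $\mu<\lambda$, and all such names lie in~$L_\lambda$. Write $p\Vdash_\lambda\psi$ if the condition $p\in L_\lambda$ forces that $\psi$, with such names as parameters, holds in~$R_\xi$. For $\psi\in\Sigma^1_1$ this relation is $\Delta_1$ over~$L_\lambda$. Indeed, by $\Sigma^1_1$-absoluteness it is computed correctly by every transitive model of $\mathbf{ZFC}^-$ that contains the names and a sufficiently large part $\col(\omega,{<}\mu)$ of the forcing, and $L_\lambda$ contains such models. Furthermore, $p\Vdash_\lambda\forall Y\psi(Y)$ holds if, and only if, $p\Vdash_\lambda\psi(\dot Y)$ holds for all names~$\dot Y$. Similarly, $p\Vdash_\lambda\neg\psi$ holds if, and only if, no $q\leq p$ has $q\Vdash_\lambda\psi$. By induction on $j\geq 1$, the relation is thus $\Pi_j$ over $L_\lambda$ for $\psi\in\Pi^1_{j+1}$, with a definition that is independent of~$\lambda$.

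For $\zeta<\xi$, the structure $L_{\lambda_\zeta}$ is $\Sigma_m$-elementary in $L_{\lambda_\xi}$. So $\Pi^1_{m+1}$-statements persist from $R_\zeta$ to~$R_\xi$. Then the same holds for $\Sigma^1_{m+1}$-statements, and (a) follows.

Membership in $C$ has a $\Pi_m$-definition, which defines $C\cap\lambda_\xi$ over~$L_{\lambda_\xi}$. Consider the $\Sigma_{m+1}$-statement that there is an increasing sequence of length $\zeta+1$ in~$C$. It holds in $L_{\lambda_\xi}$ precisely if $\zeta<\xi$. The well-orders in $R_\xi$ have exactly the order types below~$\lambda_\xi$. So $R_\xi$ interprets $L_{\lambda_\xi}$ by means of well-founded codes for levels of~$L$. This standard interpretation translates $\Sigma_j$-formulas into $\Sigma^1_{j+1}$-formulas for $j\geq 1$. The translation $\chi(\zeta)$ of our statement is thus $\Sigma^1_n$, and it satisfies~(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:choice}]
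Let $\mathfrak A$ be the $\omega$-model $\bigcup_\xi R_\xi$, expanded by the relation $X\in R_\xi$ between sets and notations. For limit notations we put
\begin{equation*}
(\alpha+\omega^{k+1})[d]=\alpha+\omega^k\cdot(d+1),
\end{equation*}
where $\omega^{k+1}$ is the last summand of the Cantor normal form. By Lemma~\ref{lem:chain}(a), the following holds in $\mathfrak A$ for each $\Sigma^1_n$-formula: for any limit $\xi$ and any parameters in~$R_\xi$, the formula has the same truth value in $R_\xi$ as in $R_{\xi[d]}$ for all sufficiently large~$d$, and the parameters lie in these models.

Choose an elementary chain $\mathfrak A\prec\mathfrak A_0\prec\mathfrak A_1\prec\dots$ with a nonstandard number $c\in\mathfrak A_0$ and with numbers $d_i\in\mathfrak A_{i+1}$ above all numbers of~$\mathfrak A_i$. Put $\xi_0=\omega^c$ and $\xi_{i+1}=\xi_i[d_i]$. The last exponent of $\xi_i$ is $c-i>0$, so each $\xi_i$ is a limit. Let $M_i$ be the model $R_{\xi_i}$ in the sense of~$\mathfrak A_i$. Then $M_i$ satisfies $\ztwo$, and the previous paragraph yields $M_i\prec_nM_{i+1}$.

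By the usual induction on formulas, the union $M=\bigcup_iM_i$ satisfies $M_i\prec_nM$ for all~$i$. So every $\Pi^1_{n+2}$-theorem of $\ztwo$ holds in~$M$. In particular, each non-empty set of notations in $M$ has a least element.

A notation $\zeta\in M_i$ satisfies $\neg\chi(\zeta)$ in $M$ precisely if $\zeta\geq\xi_i$, by Lemma~\ref{lem:chain}(b). In that case $\xi_{i+1}$ is a smaller notation that also satisfies $\neg\chi$ in~$M$. So the $\Pi^1_n$-formula $\neg\chi$ defines a non-empty class of notations without a least element. This class is not a set of~$M$. Hence $\Pi^1_n$-comprehension fails in~$M$.
\end{proof}

\end{document}
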